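\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{openproblem}{Open Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathit{Sp}}
\newcommand{\MSp}{\mathit{MSp}}
\newcommand{\PF}{\mathit{Peb}}
\newcommand{\BW}{\textsf{BW-Peb}}
\newcommand{\Bl}{\textsf{Peb}}
\newcommand{\pred}{\mathit{pred}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Neg}{\mathrm{Neg}}
\newcommand{\Pos}{\mathrm{Pos}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}

\title{The Space of Pebbling Contradictions\\ in Resolution and Polynomial Calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
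\maketitle

\begin{abstract}
A formula can have short and narrow resolution refutations and still need a lot of memory to refute. Nordstr\"om and H{\aa}stad showed this for pebbling contradictions over pyramids, and asked whether the black-white pebbling price is a lower bound on the clause space of these formulas for every graph. Ben-Sasson and Nordstr\"om later proved such a bound for a variant of the formulas built from exclusive or. The question for the original formulas has remained open, as has the corresponding question in polynomial calculus for any variant.

We prove that over every directed acyclic graph of black-white pebbling price $b$, the pebbling contradiction with at least two variables per vertex requires clause space $b-1$ in resolution and monomial space $(b-1)/2$ in polynomial calculus resolution (PCR), over any field. This gives $4$-CNF formulas of size $n$ that have resolution refutations of length $O(n)$ and width $O(1)$ but need space $\Omega(n/\log n)$ even in PCR, which is optimal.

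We also settle the converse question. For some graphs of indegree~$2$ the clause space is $\Omega(b^2/\log^2 b)$, so resolution cannot simulate black-white pebbling. This gap is the largest possible up to the logarithmic factors.
\end{abstract}

\section{Introduction}

A SAT solver that reports unsatisfiability has, in effect, produced a proof. For solvers based on clause learning this is a proof in resolution, and for solvers based on Gr\"obner bases it is a proof in polynomial calculus. The running time of the solver bounds the length of the proof, and its memory consumption bounds the space. It is therefore natural to ask how much space can be needed for formulas that are easy in every other respect. The standard test cases are the \emph{pebbling contradictions}, which state that truth propagates from the sources of a directed acyclic graph (DAG) and yet fails to reach the sink.

\subsection{Previous Work}

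Clause space in resolution was introduced by Esteban and Tor\'an~\cite{ET01}. Alekhnovich et al.~\cite{ABRW02} defined the analogous measure of monomial space for PCR, a version of polynomial calculus~\cite{CEI96} that simulates resolution. A resolution refutation of length $L$ can always be rearranged to use space $O(L/\log L)$. Atserias and Dalmau~\cite{AD08} showed that clause space is essentially at least width.

The pebbling contradiction $\PF^d_G$ of~\cite{BW01} represents each vertex of a DAG $G$ by a disjunction of $d$ variables. For fixed $d$ and bounded indegree it is refutable in linear length and constant width, so width says nothing about its space. For $d=1$ the clause space is constant~\cite{Ben09}. For $d\ge2$, Nordstr\"om~\cite{Nor09} proved a tight bound for binary trees. Nordstr\"om and H{\aa}stad~\cite{NH08} proved that the clause space is $\Theta(h)$ for pyramids, and more generally for layered spreading graphs, of height $h$. This gives space $\Theta(\sqrt n)$ for formulas of size $n$.

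Ben-Sasson and Nordstr\"om~\cite{BN08,BN11} reached the optimal $\Omega(n/\log n)$ by changing the formulas. They replaced disjunction by exclusive or, or by any \emph{non-authoritarian} function, meaning one whose value cannot be fixed by setting a single variable. The clause space is then asymptotically at least the black-white pebbling price $\BW(G)$ for every $G$. Nordstr\"om~\cite{Nor12} showed that this is tight for some graphs whose black pebbling price is much larger. Recently, Jaser and Tor\'an~\cite{JT26} proved bounds for $\PF^2_G$ over all DAGs in tree-like and in negative resolution.

For PCR, space lower bounds for $k$-CNF formulas were obtained in~\cite{FLNRT15,BG15}. Filmus et al.~\cite{FLMNV25} proved that substitution with exclusive or turns resolution width into monomial space. They used this to separate space from size and degree in PCR, by formulas that require large width in resolution. Galesi, Ko{\l}odziejczyk and Thapen~\cite{GKT25} showed that monomial space is at least about the square root of resolution width. None of these results says anything about formulas refutable in constant width. For variants of pebbling contradictions there are size-space trade-offs in PCR~\cite{HN12,BNT13}, but these bounds deteriorate with the logarithm of the proof size and do not bound space alone.

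\subsection{Questions Left Open by Previous Research}

The first question was asked in~\cite{NH08}: is the clause space of $\PF^d_G$, for $d\ge 2$, always $\Omega(\BW(G))$? The method of~\cite{BN11} does not apply, since one true variable fixes a disjunction.

The second question is whether any kind of pebbling contradiction is hard for monomial space. More broadly, can a formula with short, constant-width resolution refutations need large space in PCR?

The third question is whether resolution can always match the black-white pebbling price~\cite{Nor12,Nor13}. If so, that price would determine the clause space up to a constant factor. The first and third questions are both listed as open in~\cite{JT26}.

\subsection{Our Contribution}

We answer all three questions. Write $\Sp(F)$ for the clause space of refuting $F$ in resolution and $\MSp(F)$ for the monomial space of refuting it in PCR.

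\begin{theorem}\label{th:main}
For every DAG $G$ with a unique sink, every $d\ge2$ and every field,
\[
\Sp(\PF^d_G)\ \ge\ \BW(G)-1
\qquad\text{and}\qquad
\MSp(\PF^d_G)\ \ge\ \tfrac12\bigl(\BW(G)-1\bigr).
\]
\end{theorem}

For pyramids of height $h$ the first bound is $h/2-O(1)$, so the theorem contains the main result of~\cite{NH08}. The second bound extends the optimal separation of~\cite{BN08} to a stronger proof system, and does so with the original formulas.

\begin{corollary}\label{cor:main}
For every $k\ge4$ there are $k$-CNF formulas $F_n$ of size $\Theta(n)$ that have resolution refutations of length $O(n)$ and width $O(1)$, and for which $\Sp(F_n)$ and $\MSp(F_n)$ are both $\Theta(n/\log n)$ over every field.
\end{corollary}

No formula with a resolution refutation of length $O(n)$ needs asymptotically more space in either system. Our proof also preserves pebbling time, works for every substitution function for which the statement can hold, and extends the substitution theorem of~\cite{BN11} to PCR.

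The answer to the third question is negative.

\begin{theorem}\label{th:sep}
For every fixed $d\ge2$ there are DAGs $H_p$ with a unique sink and indegree at most $2$ such that $\BW(H_p)=O(p\log p)$ but $\Sp(\PF^d_{H_p})=\Omega(p^2)$. The same holds with exclusive or in place of disjunction.
\end{theorem}

For graphs of indegree $2$, the clause space thus always lies between $\BW(G)-1$ and $O(\BW(G)^2)$. The lower end is attained up to a constant factor, and the upper end up to a factor $O(\log^2\BW(G))$.

\section{Proof Overview and Paper Organization}\label{sec:overview}

\subsection{Proof Idea for the Space Lower Bound}

The proofs in~\cite{NH08,BN11} translate each memory configuration into pebbles separately. For disjunctions this is difficult. A few clauses can imply very many statements of the form ``one of these vertices is true,'' and the configuration does not reveal which vertex is going to matter.

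We instead look at the whole refutation at once. We try to find truth value assignments $x_0,\dots,x_\tau$ such that $x_t$ satisfies the configuration at time $t$. For this it suffices that no monomial changes its value while it is in memory, and that each axiom holds at the moment it is downloaded. The attempt must fail, and the way it fails will be a pebbling.

For each time $t$ we keep a set $\alpha_t$ of true vertices, initially empty. A true vertex can be represented by several assignments to its variables. By Hall's theorem, this freedom lets us set all monomials in memory to zero except those in a \emph{core}. Only the core can force us to make a vertex $v$ true at time $t$. It does so either because $v$ is true at a neighbouring time, or because an axiom for $v$ is being downloaded and the predecessors of $v$ are true.

We add forced vertices until none remain. A matching argument shows that $\alpha_t$ never has more than two vertices per monomial. The sink must become true at some time, since otherwise we could satisfy every configuration. Finally, each interval of time during which a vertex is true grew from a moment at which its predecessors were true. We give the vertex a white pebble before that moment and a black pebble after it.

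Matching each monomial to two groups of variables is an idea from the locality lemma of~\cite{ABRW02}, developed further in~\cite{BG15}. What is new here is to choose the matchings for all times together, and to let the set of true vertices grow both forwards and backwards in time.

\subsection{Detailed Overview of the Formal Proof}

Let $F[f]$ be the formula obtained by substituting a Boolean function $f$ for each variable of $F$, and write $\PF_G=\PF^1_G$. Call $f$ \emph{admissible} if it is neither constant nor a conjunction of literals. Disjunction and exclusive or of $d\ge2$ variables are admissible. Throughout the paper we set
\[
c=1\ \text{ for resolution},\qquad c=2\ \text{ for PCR},
\]
and \emph{space} means clause space or monomial space accordingly.

\begin{theorem}\label{th:translate}
Let $G$ be a DAG with a unique sink and let $f$ be admissible. If $\PF_G[f]$ has a refutation in space $s$ with $L$ axiom downloads, then $G$ has a complete black-white pebbling with at most $cs+1$ pebbles and at most $4L$ moves.
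\end{theorem}

In particular, every time-space trade-off for black-white pebbling holds for these formulas in both systems, with only a constant-factor loss.

\begin{proof}[Proof of Theorem~\ref{th:main} and Corollary~\ref{cor:main}]
For the theorem, apply Theorem~\ref{th:translate} with $f$ the disjunction of $d$ variables. For the corollary, let $F_n=\PF^{k-2}_{G_n}$ with $G_n$ the graphs of Theorem~\ref{th:peb}(2). The lower bounds follow from Theorem~\ref{th:main}, and the upper bounds from Theorem~\ref{th:upper}(1,2).
\end{proof}

The same technique gives a result for arbitrary formulas. For resolution it is due to~\cite{BN11}.

\begin{theorem}\label{th:subst}
Let $F$ be a CNF formula and let $f$ be non-authoritarian. If $F[f]$ has a PCR refutation in monomial space $s$ with $L$ axiom downloads, then $F$ has a resolution refutation with at most $L$ axiom downloads in which every configuration mentions at most $2s$ distinct variables.
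\end{theorem}

\subsection{Overview of the Separation from Black-White Pebbling}

We form a graph $G^{(q)}$ by replacing each vertex of $G$ with $q$ parallel copies. This multiplies the black-white price by at most about $q$. A clause that merely assumes the truth of a vertex of $G$ must now mention all $q$ copies. When $q$ is logarithmic in the space, all such clauses in memory can be satisfied at once by a random choice of representations, much as in the restriction argument of~\cite{Ben09}. White pebbles then become useless, and the refutation must pay the black pebbling price $\Bl(G)$.

\begin{theorem}\label{th:lanes}
Let $G$ be a DAG with a unique sink and indegree at most $\ell$, where $\ell\ge1$. Let $q\ge2$, and let $f$ be admissible of arity $d$. The graph $G^{(q)}$ has a unique sink and indegrees $0$ or $2$, and the following hold.
\begin{enumerate}
\item $\BW(G^{(q)})\le q\cdot\BW(G)+2$.
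\item If $\PF_{G^{(q)}}[f]$ has a resolution refutation in clause space $s$, and $s(1-2^{-d})^{q-1}<1$, then $\Bl(G)\le(\ell+1)s+1$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:sep}]
Let $G_p$ be the graphs of Theorem~\ref{th:peb}(5), with indegree at most $\ell=O(1)$. Set $q=\lceil 2^{d+1}\ln p\rceil+2$ and $H_p=G_p^{(q)}$. Then $\BW(H_p)\le q(3p+1)+2=O(p\log p)$. Consider a refutation in clause space $s\le p^2$. We have $s(1-2^{-d})^{q-1}\le p^2e^{-(q-1)/2^d}<1$, and hence $s\ge(p^2-1)/(\ell+1)$.
\end{proof}

\subsection{Paper Organization}

Section~\ref{sec:prelim} gives the definitions, and Section~\ref{sec:review} states the known results that we use. Section~\ref{sec:glue} shows how to choose assignments consistently along a refutation. Theorems~\ref{th:translate} and~\ref{th:subst} are proved in Section~\ref{sec:induce}, and Theorem~\ref{th:lanes} in Section~\ref{sec:sep}. Section~\ref{sec:open} lists open problems.

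\section{Formal Preliminaries}\label{sec:prelim}

\subsection{Resolution and Polynomial Calculus}

Clauses never contain a pair of complementary literals. A \emph{refutation} of a CNF formula $F$ is a sequence of sets of lines $\CC_0=\emptyset,\CC_1,\dots,\CC_\tau$, called \emph{configurations}, the last of which contains contradiction. Step $t$ obtains $\CC_t$ from $\CC_{t-1}$ by \emph{downloading} a clause of $F$ (an \emph{axiom}), by \emph{erasing} a line, or by \emph{inferring} a new line.

In \emph{resolution} the lines are clauses, contradiction is the empty clause, and $C\lor D$ may be inferred from $C\lor x$ and $D\lor\bar x$. The \emph{length} is the number of downloads and inferences, the \emph{width} is the size of a largest clause, and the \emph{clause space} is $\max_t|\CC_t|$.

In \emph{PCR} the lines are polynomials over a field, with a formal variable for each literal. An assignment gives $x$ a value in $\{0,1\}$ and $\bar x$ the value $1-x$. It \emph{satisfies} a polynomial if the polynomial evaluates to $0$. A clause $C$ is represented by the monomial $\prod_{a\in C}\bar a$, and contradiction is the polynomial $1$. One may infer $x^2-x$ and $x+\bar x-1$, linear combinations of lines, and products of a line with a literal. The \emph{monomial space} is the largest number of distinct monomials in a configuration.

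Our lower bounds use only the soundness of these rules. They hold even if any line implied by the current configuration may be inferred in one step. We may therefore view a resolution refutation as a PCR refutation in which every line is a monomial.

\subsection{Pebble Games and Pebbling Contradictions}

Let $G$ be a DAG with unique sink $z$, and let $\pred(v)$ be the set of immediate predecessors of $v$. In the \emph{black-white pebble game}~\cite{CS76} each vertex holds at most one pebble. A white pebble may be placed, and a black pebble removed, at any time. A black pebble may be placed on $v$, and a white pebble removed from $v$, only when all of $\pred(v)$ is pebbled. A \emph{complete} pebbling starts with no pebbles and ends with only a black pebble on $z$. The price $\BW(G)$ is the least number of simultaneous pebbles that suffices for a complete pebbling. The price $\Bl(G)$ is defined in the same way using only black pebbles.

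Let $f:\{0,1\}^d\to\{0,1\}$ be non-constant. To form $F[f]$, give each variable $v$ of $F$ a \emph{block} $x(v)$ of $d$ new variables. Replace each clause $C$ of $F$ by a set $C[f]$ of clauses, over the blocks of its variables, that is equivalent to $C$ with $f(x(v))$ in place of each $v$. Our lower bounds hold for any choice of these sets. For a monomial $m$, we write $m_v$ for the product of its literals from block $v$, so that $m=\prod_v m_v$. For a clause $C$, we write $C_v$ for the disjunction of its literals from block $v$.

\begin{definition}[Pebbling contradiction]
The formula $\PF_G$ has a variable for each vertex. It consists of the clause $\bigvee_{u\in\pred(v)}\bar u\lor v$ for each vertex $v$, and the clause $\bar z$. The clauses of $\PF_G[f]$ that arise from these are called the \emph{axioms for $v$} and the \emph{target axioms}, respectively. The formula $\PF^d_G$ is $\PF_G[f]$ for $f$ the disjunction of $d$ variables, expanded by the distributive law.
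\end{definition}

If $f$ is admissible, then $f^{-1}(1)$ is non-empty and is not a subcube. The smallest subcube containing it therefore also contains a point $a^0$ with $f(a^0)=0$. We fix such a point. The only property of $f$ and $a^0$ that we need is that
\begin{equation}\label{eq:hull}
\text{every literal satisfied by $a^0$ is also satisfied by some $a\in f^{-1}(1)$.}
\end{equation}
For disjunction, $a^0$ is the all-zero assignment.

\section{Review of Related Work}\label{sec:review}

We quote the following results about pebble games. All graphs have a unique sink.

\begin{theorem}\label{th:peb}\leavevmode
\begin{enumerate}
\item \textup{\cite{HPV77}} A DAG with $n$ vertices and bounded indegree has $\Bl(G)=O(n/\log n)$.
\item \textup{\cite{GT78}} There are DAGs $G_n$ with $\Theta(n)$ vertices, indegrees $0$ or $2$, and $\BW(G_n)=\Omega(n/\log n)$.
\item \textup{\cite{Kla85}} The pyramid of height $h$ has black-white price $h/2+O(1)$.
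\item \textup{\cite{Mey81}} For every DAG, $\Bl(G)=O(\BW(G)^2)$.
\item \textup{\cite{KS91}, see also \cite[Lemma 1.7]{Nor12}.} There are DAGs $G_p$ of bounded indegree and size $\exp(\Theta(p\log p))$ with $\BW(G_p)\le3p+1$ and $\Bl(G_p)\ge p^2$.
\end{enumerate}
\end{theorem}

We also use the following upper bounds on proofs.

\begin{theorem}\label{th:upper}
Fix $d$, and let $G$ have indegrees $0$ or $2$.
\begin{enumerate}
\item \textup{\cite{BIW04,NH08}} The formula $\PF^d_G$ has a resolution refutation of length $O(|V(G)|)$ and width $O(1)$. Also, $\Sp(\PF^d_G)\le\Bl(G)+O(1)$.
\item \textup{\cite{ET01,HPV77,ABRW02}} If $F$ has a resolution refutation of length $L$, then $\Sp(F)=O(L/\log L)$. For every $F$, $\MSp(F)=O(\Sp(F))$.
\end{enumerate}
\end{theorem}

Over the graphs $G_p$ themselves, the clause space of pebbling contradictions is $O(p)$~\cite{Nor12}. Together with Theorem~\ref{th:sep}, this shows that neither of the two pebbling prices determines clause space.

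\section{Gluing Assignments Along a Refutation}\label{sec:glue}

\subsection{The Core of a Set of Monomials}

Let $M$ be a finite set in which each $m\in M$ has a finite set $N(m)$ of \emph{neighbours}. For $D\subseteq M$, write $N(D)=\bigcup_{m\in D}N(m)$.

\begin{definition}[Core]
The \emph{core} of $(M,N)$ is a set $\Gamma\subseteq M$ that maximizes $\delta(\Gamma)=c|\Gamma|-|N(\Gamma)|$ and is inclusion-minimal among the maximizers. We fix one such set for each pair $(M,N)$.
\end{definition}

\begin{lemma}\label{lem:core}
Let $\Gamma$ be the core and let $K=N(\Gamma)$.
\begin{enumerate}
\item There are pairwise disjoint sets $P(m)\subseteq N(m)\setminus K$ of size $c$, one for each $m\in M\setminus\Gamma$.
\item For each $m_0\in\Gamma$ there is a map $\varphi:K\to\Gamma$ with $v\in N(\varphi(v))$ for all $v$, under which every element has at most $c$ preimages and $m_0$ has at most $c-1$.
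\end{enumerate}
In particular, $|K|\le c|M|$.
\end{lemma}

\begin{proof}
For $D\subseteq M\setminus\Gamma$, the inequality $\delta(\Gamma\cup D)\le\delta(\Gamma)$ says that $|N(D)\setminus K|\ge c|D|$. Part~1 follows from Hall's theorem, applied to $c$ copies of each element of $M\setminus\Gamma$.

For part~2, take a non-empty $X\subseteq K$ and let $D$ be the set of elements of $\Gamma$ with a neighbour in $X$. Then $D\ne\emptyset$, so $\delta(\Gamma\setminus D)<\delta(\Gamma)$ by minimality. This gives
\[
c|D|>|K\setminus N(\Gamma\setminus D)|\ge|X|.
\]
By Hall's theorem, $K$ can be matched into a set consisting of $c-1$ copies of $m_0$ and $c$ copies of every other element of $\Gamma$.
\end{proof}

\subsection{The Gluing Lemma}

Fix a refutation $\CC_0,\dots,\CC_\tau$ of a formula whose variables are divided into blocks of size $d$. Let $M_t$ be the set of monomials in $\CC_t$. Suppose that for each time $t$ and block $v$ we are given a non-empty set $A_t(v)\subseteq\{0,1\}^d$ of permitted values. For $m\in M_t$, define
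\begin{equation}\label{eq:nbr}
N_t(m)=\{v \mid m_v(a)=0\text{ for some }a\in A_t(v)\}.
\end{equation}
Let $\Gamma_t$ be the core of $(M_t,N_t)$. Let $K_t$ and $P_t(m)$ be the corresponding sets from Lemma~\ref{lem:core}.

\begin{definition}[Stability]
The family $(A_t(v))$ is \emph{stable} if the following hold whenever $|t-t'|=1$ and $m\in\Gamma_t\cap M_{t'}$:
\begin{enumerate}
\item[(a)] $N_{t'}(m)\subseteq N_t(m)$;
\item[(b)] if also $m\in\Gamma_{t'}$, then $A_t(v)=A_{t'}(v)$ for all $v\in N_t(m)$.
\end{enumerate}
\end{definition}

\begin{lemma}[Gluing lemma]\label{lem:glue}
If $(A_t(v))$ is stable, then some step $t$ downloads an axiom whose monomial lies in $\Gamma_t$ and which is falsified by some assignment in $\prod_vA_t(v)$.
\end{lemma}

\begin{proof}
We construct assignments $x_t\in\prod_vA_t(v)$ such that
\begin{align}
m(x_t)&=0 &&\text{for } m\in M_t\setminus\Gamma_t,\label{eq:zero}\\
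m(x_t)&\le m(x_{t-1}) &&\text{for } m\in M_{t-1}\cap M_t,\text{ with equality if }c=2.\label{eq:keep}
\end{align}

A \emph{run} is a pair $(v,I)$, where $I$ is a maximal interval of times $t$ throughout which $v\in K_t$ and $A_t(v)$ does not change. A \emph{crossing} is a triple $(m,t,t')$ with $m\in\Gamma_t$ and $m\in M_{t'}\setminus\Gamma_{t'}$. Here we require $t'=t-1$ if $c=1$, and $t'=t\pm1$ if $c=2$.

Consider a crossing $(m,t,t')$ and a block $v\in P_{t'}(m)$. Then $v\notin K_{t'}$, whereas (a) gives
\[
v\in N_{t'}(m)\subseteq N_t(m)\subseteq K_t.
\]
So $v$ has a run that contains $t$ but not $t'$. We \emph{offer} this run to the crossing. In this way each crossing is offered $c$ distinct runs.

A run $(v,[t_1,t_2])$ can only be offered to a crossing with $(t,t')=(t_1,t_1-1)$ or, if $c=2$, with $(t,t')=(t_2,t_2+1)$. In either case $m$ is determined by the condition $v\in P_{t'}(m)$. So each run is offered at most $c$ times. It follows that any $r$ crossings are together offered at least $r$ runs. By Hall's theorem we can assign to each crossing one of the runs offered to it, using no run twice.

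Now give each run $(v,I)$ a value $a$ that is permitted for $v$ during $I$. If the run is assigned to the crossing $(m,t,t')$, choose $a$ with $m_v(a)=0$; this is possible because $v\in N_t(m)$. Define $x_t$ as follows.
\begin{itemize}
\item For $v\in K_t$, let $x_t(v)$ be the value of the run of $v$ that contains $t$.
\item For $v\in P_t(m)$ with $m\in M_t\setminus\Gamma_t$, choose $x_t(v)\in A_t(v)$ with $m_v(x_t(v))=0$.
\item For all other $v$, choose $x_t(v)\in A_t(v)$ arbitrarily.
\end{itemize}
These cases are disjoint, and \eqref{eq:zero} holds. Moreover, $m(x_t)=0$ for every crossing $(m,t,t')$.

To check \eqref{eq:keep}, let $m\in M_{t-1}\cap M_t$. If $m$ is in neither core, both values are $0$. If $m$ is in $\Gamma_t$ only, then $(m,t,t-1)$ is a crossing, and again both values are $0$. If $m$ is in $\Gamma_{t-1}$ only, then $m(x_t)=0$; and when $c=2$, the crossing $(m,t-1,t)$ gives $m(x_{t-1})=0$ as well.

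Finally, suppose that $m$ is in both cores. By (a), $N_{t-1}(m)=N_t(m)$. For $v$ in this set, (b) shows that $t-1$ and $t$ belong to the same run of $v$, so $x_{t-1}(v)=x_t(v)$. For every other $v$, the factor $m_v$ equals $1$ on all values permitted at either time. Hence $m(x_{t-1})=m(x_t)$.

Suppose now that the conclusion of the lemma fails. We show by induction that $x_t$ satisfies $\CC_t$. By \eqref{eq:keep}, $x_t$ satisfies every line in $\CC_{t-1}\cap\CC_t$; when $c=1$ we use here that each line is a single monomial. This handles erasure. In the other two kinds of step, $x_t$ satisfies all of $\CC_{t-1}$, and so it satisfies any inferred line. A downloaded axiom is satisfied by \eqref{eq:zero} if its monomial is outside $\Gamma_t$, and by our supposition otherwise. Thus $x_\tau$ satisfies $\CC_\tau$, which is impossible.
\end{proof}

\section{Refutations Induce Black-White Pebblings}\label{sec:induce}

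\subsection{Definition of the Sets of True Vertices}

Fix an admissible $f$ and a refutation of $\PF_G[f]$ in space $s$ with $L$ downloads. We say that a monomial $m$ \emph{touches} a vertex $v$ if $m_v(a)=0$ for some $a\in f^{-1}(1)$.

Given sets $\alpha_0,\dots,\alpha_\tau\subseteq V(G)$, define the permitted values by
\[
A_t(v)=\begin{cases}f^{-1}(1)&\text{if }v\in\alpha_t,\\ \{a^0\}&\text{otherwise.}\end{cases}
\]
This determines $N_t$, $\Gamma_t$ and $K_t$ as in Section~\ref{sec:glue}. They depend only on $M_t$ and $\alpha_t$. From \eqref{eq:hull} and \eqref{eq:nbr} we obtain two facts:
\begin{align}
&\text{if $v\in N_t(m)$, then $m$ touches $v$;}\label{eq:t1}\\
&\text{if $m$ touches $v$ and $v\in\alpha_t$, then $v\in N_t(m)$.}\label{eq:t2}
\end{align}

Start with all $\alpha_t$ empty, and repeat the following operation for as long as possible. Choose a time $t$ and a vertex $v\notin\alpha_t$ that is touched by a monomial in the current core $\Gamma_t$, such that either
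\begin{enumerate}
\item[(i)] $v\in\alpha_{t'}$ for some $t'$ with $|t-t'|=1$, or
\item[(ii)] step $t$ downloads an axiom for $v$, and $\pred(v)\subseteq\alpha_t$.
\end{enumerate}
Add $v$ to $\alpha_t$, and recompute $N_t$, $\Gamma_t$ and $K_t$. The sets $\alpha_t$ only grow, so the process terminates.

\subsection{Few Vertices Are True at Any Time}

The core can both gain and lose monomials as $\alpha_t$ grows. The next lemma shows that we can nevertheless charge every true vertex to a monomial.

\begin{lemma}\label{lem:small}
Throughout the process, $|\alpha_t|\le c|M_t|\le cs$ for all $t$.
\end{lemma}

\begin{proof}
Fix $t$. We maintain a map $\psi:\alpha_t\to M_t$ such that $\psi(u)$ touches $u$ for every $u$, and each monomial has at most $c$ preimages. Initially $\psi$ is the empty map.

Suppose that $v$ is about to be added to $\alpha_t$ and is touched by $m_0\in\Gamma_t$. All notation refers to the moment before the addition. Let $\varphi:K_t\to\Gamma_t$ be given by Lemma~\ref{lem:core}(2) for this $m_0$. Define $\psi'$ on $\alpha_t\cup\{v\}$ by
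\[
\psi'(u)=\begin{cases}
\varphi(u)&\text{if }u\in K_t,\\
\psi(u)&\text{if }u\in\alpha_t\setminus K_t,\\
m_0&\text{if }u=v\notin K_t.
\end{cases}
\]
In each case $\psi'(u)$ touches $u$; in the first case this follows from \eqref{eq:t1}. For $u\in\alpha_t\setminus K_t$ we have $u\in N_t(\psi(u))$ by \eqref{eq:t2}, so $\psi(u)\notin\Gamma_t$. A monomial in $\Gamma_t$ therefore receives only its preimages under $\varphi$, except that $m_0$ may also receive $v$. A monomial outside $\Gamma_t$ receives only preimages under $\psi$. Hence no monomial has more than $c$ preimages.
\end{proof}

\subsection{The Sink Becomes True}

From now on, $\alpha_t$ denotes the set obtained when the process has terminated.

\begin{lemma}\label{lem:sink}
There is a time $t$ with $z\in\alpha_t$.
\end{lemma}

\begin{proof}
We first verify stability. Let $|t-t'|=1$ and $m\in\Gamma_t\cap M_{t'}$.

For (a), let $v\in N_{t'}(m)$. Then $m$ touches $v$ by \eqref{eq:t1}. If $v\in\alpha_t$, then $v\in N_t(m)$ by \eqref{eq:t2}. If $v\notin\alpha_t$, then $v\notin\alpha_{t'}$, since rule (i) no longer applies. In that case $A_t(v)=A_{t'}(v)$, and again $v\in N_t(m)$.

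For (b), suppose that $m$ lies in both cores and that $v\in N_t(m)$. Then $m$ touches $v$. Rule (i) applies neither at $t$ nor at $t'$, so $v\in\alpha_t$ if and only if $v\in\alpha_{t'}$.

Lemma~\ref{lem:glue} now gives a step $t$ that downloads a monomial $m\in\Gamma_t$, and an assignment $x\in\prod_vA_t(v)$ with $m(x)=1$. Note that $f(x(v))=1$ exactly when $v\in\alpha_t$.

Suppose that $m$ is an axiom for a vertex $v$. Since $x$ falsifies it, $\pred(v)\subseteq\alpha_t$ and $v\notin\alpha_t$. Changing $x(v)$ to any $a\in f^{-1}(1)$ satisfies the axiom, so $m_v(a)=0$ and $m$ touches $v$. But then rule (ii) still applies, a contradiction. Hence $m$ is a target axiom, and since $x$ falsifies it, $z\in\alpha_t$.
\end{proof}

\subsection{Wrapping up the Proof}

\begin{proof}[Proof of Theorem~\ref{th:translate}]
A \emph{stay} of a vertex $v$ is a maximal interval $I$ of times $t$ with $v\in\alpha_t$. Among the times in $I$, let $t(v,I)$ be the one at which the process first added $v$. This addition cannot have used rule (i), since the neighbouring time would belong to $I$ and would have received $v$ earlier. So step $t(v,I)$ downloads an axiom for $v$, and $\pred(v)\subseteq\alpha_{t(v,I)}$. Different stays thus correspond to different downloads, and there are at most $L$ stays.

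By Lemma~\ref{lem:sink}, the sink has a stay. Keep one of its stays and discard the others. Note that $\alpha_0=\emptyset$, since $M_0=\emptyset$. For $t=1,\dots,\tau$, make the following moves in order.
\begin{enumerate}
\item Remove the pebble from each vertex other than $z$ that has a stay ending at $t-1$.
\item Place a white pebble on each vertex that has a stay beginning at $t$.
\item If $t=t(v,I)$ for a stay $I$ of $v$, remove the white pebble from $v$ and place a black pebble on $v$.
\end{enumerate}
At the end, remove all pebbles except the one on $z$.

During item~3 all of $\alpha_t\setminus\{z\}$ is pebbled. This set includes $\pred(v)$, so both moves are legal. Each pebble turns black before its stay is over, so all other removals are legal too. We therefore have a complete pebbling with at most four moves per stay. At every moment the pebbles lie in $\alpha_t\cup\{z\}$ for some $t$, so by Lemma~\ref{lem:small} there are at most $cs+1$ of them.
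\end{proof}

\subsection{A Substitution Theorem for Arbitrary Formulas}

\begin{proof}[Proof of Theorem~\ref{th:subst}]
We will use permitted sets $A_t(v)=f^{-1}(\beta_t(v))$ for assignments $\beta_t$ to the variables of $F$. Since $f$ is non-authoritarian, every variable of a block takes both values on $f^{-1}(0)$ and on $f^{-1}(1)$. So $N_t(m)$ is the set of blocks occurring in $m$, whatever $\beta_t$ is. The sets $\Gamma_t$ and $K_t$ therefore depend only on the refutation, and $|K_t|\le2s$ by Lemma~\ref{lem:core}.

Call step $t$ \emph{relevant} if it downloads a monomial in $\Gamma_t$. In that case, let $C_t$ be the clause of $F$ from which this axiom arises. Every clause of $C_t[f]$ mentions the block of every variable of $C_t$, since otherwise we could falsify it while satisfying $C_t$ through the missing block. So all variables of $C_t$ lie in $K_t$.

Let $\DD_0=\emptyset$. To form $\DD_t$, take the clauses of $\DD_{t-1}$ whose variables lie in $K_t$, add $C_t$ if step $t$ is relevant, and then add all clauses over $K_t$ implied by these. By implicational completeness, resolution with weakening can pass from $\DD_{t-1}$ to $\DD_t$ with every configuration over $K_{t-1}$ or over $K_t$. Weakening can be eliminated without adding variables or downloads. It remains to show that some $\DD_t$ contains the empty clause.

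Suppose not, and choose $\beta_\tau$ satisfying $\DD_\tau$. Given $\beta_t$ satisfying $\DD_t$, we claim that its restriction to $K_{t-1}\cap K_t$ extends to an assignment $\beta_{t-1}$ satisfying $\DD_{t-1}$. Otherwise the clause negating this restriction would belong to $\DD_{t-1}$, and hence to $\DD_t$.

Consecutive assignments $\beta_{t-1}$ and $\beta_t$ now agree on $K_{t-1}\cap K_t$, so the family $(A_t(v))$ is stable. Lemma~\ref{lem:glue} gives a relevant step $t$ at which $\beta_t$ falsifies $C_t$. This contradicts $C_t\in\DD_t$.
\end{proof}

\subsection{Optimality of the Result}

Admissibility cannot be dropped from Theorem~\ref{th:translate}. If $f$ is a conjunction of literals, then the natural encoding of $\PF_G[f]$ is a Horn formula after some variables are negated. It can then be refuted in clause space $3$ by resolving away the literals of the target axiom in reverse topological order.

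Our proof for $c=2$ used only that the truth value of a line is determined by the values of its monomials. It therefore applies to \emph{functional calculus}~\cite{ABRW02}, in which a line is any Boolean function of a set of monomials and every sound inference is allowed. In that system the bound is tight for every graph.

\begin{proposition}
For admissible $f$ of arity $d$, the monomial space of refuting $\PF_G[f]$ in functional calculus is at least $(\BW(G)-1)/2$ and at most $d\cdot\BW(G)+1$.
\end{proposition}

\begin{proof}
Only the upper bound remains. Follow an optimal pebbling, and maintain a line that is a function of the variables of the pebbled vertices. The line says that each black-pebbled vertex is true if all its white-pebbled ancestors are true.

Placing a white pebble or removing a black one weakens this statement. When a black pebble is placed on $v$, or a white pebble is removed from $v$, all of $\pred(v)$ is pebbled. By the old line, these predecessors are true whenever the white-pebbled proper ancestors of $v$ are true. So the new line follows from the old line and the axioms for $v$. We download these axioms one at a time and conjoin them to the line, which costs one extra monomial. At the end the line says that $z$ is true, and we conjoin the target axioms in the same way.
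\end{proof}

\section{Resolution Cannot Simulate Black-White Pebbling}\label{sec:sep}

In this section we prove Theorem~\ref{th:lanes}.

\subsection{The Graph Construction}

Add to $G$ a new vertex $*$ whose only predecessor is $z$. To avoid confusion, we call the vertices of this extended graph \emph{nodes}. Fix a topological order of the nodes.

\begin{definition}
The graph $G^{(q)}$ has a \emph{region} $R_v$ for each node $v$. The region consists of $q$ disjoint \emph{lanes}, except that $R_*$ has only one lane. Each lane has an \emph{output} vertex, and $O_v$ is the set of outputs in $R_v$.

If $v$ is a source, each lane is a single source vertex, which is its output. Otherwise, let $o_1,\dots,o_r$ enumerate $\bigcup_{u\in\pred(v)}O_u$. Each lane of $v$ is then a path $y_2,\dots,y_r$ of new vertices with output $y_r$. The predecessors of $y_2$ are $o_1$ and $o_2$, and for $i>2$ the predecessors of $y_i$ are $y_{i-1}$ and $o_i$.
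\end{definition}

The unique sink of $G^{(q)}$ is the output of $R_*$.

\begin{proof}[Proof of Theorem~\ref{th:lanes}(1)]
Represent a pebble on $v$ by $q$ pebbles of the same colour on $O_v$. When the outputs of all predecessors of $v$ are pebbled, two extra pebbles suffice to walk a black pebble along a lane of $v$. This lets us place a black pebble on the output of the lane, or remove a white pebble from it. We treat the lanes one at a time. Once $O_z$ is black-pebbled, we walk along the lane of $*$ and remove the other pebbles.
\end{proof}

\subsection{States That Support Clauses}

\begin{definition}[State]
A \emph{state} is a triple $(E,B,\rho)$. Here $E$ is a set of \emph{enabled} nodes, $B\subseteq V(G)\setminus\{z\}$ is a set of \emph{black} nodes, and $\rho$ is a partial map from $V(G^{(q)})$ to $f^{-1}(1)$. Vertices in the domain of $\rho$ are \emph{pinned}. We require that
\begin{enumerate}
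\item[(S1)] every node in $E\setminus B$ has a predecessor outside $B$;
\item[(S2)] for every node $v\notin B$, at most one vertex of $R_v$ is pinned.
\end{enumerate}
\end{definition}

Fix a state. For $W\subseteq V(G^{(q)})$, let $\cl(W)$ be the least set $T\supseteq W$ with the following two properties: $T$ contains $R_v$ for every $v\in B$; and for $v\in E$, it contains every vertex of $R_v$ whose predecessors are all in $T$. A node $v$ is \emph{full} for $W$ if $v\notin B$ and $O_v\subseteq\cl(W)$. These notions do not depend on $\rho$.

A set $T$ is \emph{legal} if $T=\cl(T)$ and no node is full for $T$. The \emph{true values} of a vertex $y$ are $\rho(y)$ alone if $y$ is pinned, and all of $f^{-1}(1)$ otherwise. An assignment is \emph{allowed} if, for some legal $T$, it gives each $y\in T$ one of its true values and each $y\notin T$ the value $a^0$. The state \emph{supports} a clause if every allowed assignment satisfies it.

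Support is preserved by sound inference. Every state supports the target axioms, since $*\notin B$. It also supports the axioms for all vertices in enabled regions. For a clause $C$, define
\[
\Neg(C)=\{y\mid a^0\text{ satisfies }C_y\},\qquad
\Pos(C)=\{y\mid\text{every true value of $y$ satisfies }C_y\}.
\]
Only $\Pos(C)$ depends on the state, and only through $\rho$.

\begin{lemma}\label{lem:support}
A state supports $C$ if and only if $\cl(\Neg(C))$ meets $\Pos(C)$ or some node is full for $\Neg(C)$.
\end{lemma}

\begin{proof}
An allowed assignment falsifying $C$ exists exactly when some legal $T$ contains $\Neg(C)$ and avoids $\Pos(C)$. Any such $T$ contains $\cl(\Neg(C))$, and if one exists then $\cl(\Neg(C))$ is itself such a set.
\end{proof}

\begin{lemma}\label{lem:lane}
Suppose that $v\notin B$ and that no predecessor of $v$ is full for $W$. Then every lane of $v$ whose output is in $\cl(W)$ meets $W$.
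\end{lemma}

\begin{proof}
If $v\notin E$, then $\cl(W)\cap R_v=W\cap R_v$, and we are done. If $v\in E$, then by (S1) it has a predecessor $u\notin B$. Since $u$ is not full, some $o\in O_u$ lies outside $\cl(W)$. Suppose that a lane of $v$ avoids $W$ and has its output in $\cl(W)$. Going backwards along the lane, we find that all its vertices and all their predecessors are in $\cl(W)$. This includes $o$, a contradiction.
\end{proof}

In particular, if any node is full for $W$, then $W$ meets every lane of the first full node. Hence no node is full for $\emptyset$, and by Lemma~\ref{lem:support} no state supports the empty clause.

\subsection{Few Clauses Need Few Nodes}

\begin{lemma}\label{lem:compress}
If $(E,B,\rho)$ supports a set $\CC$ of at most $s$ clauses, then $\CC$ is also supported by a state $(E',B',\rho')$ with $B'\subseteq B$ and $|E'\cup B'|\le(\ell+1)s$.
\end{lemma}

\begin{proof}
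Call $C$ \emph{settled} if $\Neg(C)\cap\Pos(C)\ne\emptyset$. Keeping $E$ and $B$ fixed, choose $\rho$ to maximize the number of settled clauses in $\CC$, subject to (S2) and to the support of $\CC$. Using Lemma~\ref{lem:support}, give each $C\in\CC$ a \emph{home} node by the first of the following rules that applies.
\begin{itemize}
\item If $C$ is settled, its home is a node whose region meets $\Neg(C)\cap\Pos(C)$.
\item If some node is full for $\Neg(C)$, its home is the first such node.
\item Otherwise, its home is a node whose region meets $\cl(\Neg(C))\cap\Pos(C)$.
\end{itemize}
Let $U$ be the set of homes, so that $|U|\le s$. We claim that
\begin{equation}\label{eq:local}
\Neg(C)\subseteq\bigcup_{v\in U\cup B}R_v\qquad\text{for every unsettled }C\in\CC.
\end{equation}
Suppose instead that $y\in\Neg(C)\cap R_v$ with $v\notin U\cup B$. By \eqref{eq:hull}, some $a\in f^{-1}(1)$ satisfies $C_y$. Remove the pin in $R_v$, if there is one, and pin $y$ to $a$. This preserves (S2) and changes no pin in a home region. So all clauses of $\CC$ remain supported, and the settled ones remain settled. But now $C$ is settled as well, contrary to the choice of $\rho$. This proves \eqref{eq:local}.

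Define
\[
E'=E\cap U,\qquad B'=B\cap\Bigl(U\cup\bigcup_{v\in U}\pred(v)\Bigr),
\]
and let $\rho'$ be the restriction of $\rho$ to the regions of nodes in $U$. The size bound is clear. A node of $U$ lies in $B'$ exactly when it lies in $B$, so (S1) and (S2) are inherited. Settled clauses remain settled, and hence supported.

Now let $C$ be unsettled, with home $h$, and put $W=\Neg(C)$. Write $\cl'$ for closure in the new state, and note that $\cl'(W)\subseteq\cl(W)$. No node before $h$ is full for $W$ in the old state. We show by induction along the order that
\[
\cl'(W)\cap R_v=\cl(W)\cap R_v\qquad\text{for all $v\in U$ up to and including $h$.}
\]
If $v\in B$, both sides equal $R_v$. Otherwise $v$ is enabled in both states or in neither. It therefore suffices to show that the two closures agree on $O_u$ for each $u\in\pred(v)$. There are three cases.
\begin{itemize}
\item If $u\in B$, then $u\in B'$, and both closures contain $O_u$.
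\item If $u\in U$, they agree by the induction hypothesis.
\item If $u\notin U\cup B$, then $W$ avoids $R_u$ by \eqref{eq:local}. By Lemma~\ref{lem:lane}, $\cl(W)$ avoids $O_u$, and hence so does $\cl'(W)$.
\end{itemize}
Thus the closure is unchanged in $R_h$, and so are the pins. By Lemma~\ref{lem:support}, the new state supports $C$.
\end{proof}

\subsection{Extracting a Black Pebbling}

\begin{proof}[Proof of Theorem~\ref{th:lanes}(2)]
We follow the refutation and maintain a state $(E,B,\rho)$ that supports the current configuration and satisfies $|E\cup B|\le(\ell+1)s$. We also play the black pebble game on $G$, keeping pebbles exactly on $B$. Initially $E$, $B$ and $\rho$ are empty. Erasures, inferences and downloads of target axioms require no change of state.

Suppose that an axiom for a vertex of $R_v$ is downloaded. Let $E^+=E\cup\{v\}$. Obtain $B^+$ from $B$ by adding, for as long as possible, a node of $E^+\setminus\{*\}$ whose predecessors are all already present. These additions are legal black pebble placements, and $|B^+|\le(\ell+1)s+1$. If $z$ is added, we have pebbled $G$ within the claimed bound, and we stop.

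Otherwise $(E^+,B^+)$ satisfies (S1). Extend $\rho$ to $\rho^+$ by pinning every unpinned vertex in the regions of $B^+\setminus B$ to an independent, uniformly random element of $f^{-1}(1)$. Then $(E^+,B^+,\rho^+)$ is a state, and it supports the new axiom.

Let $C$ be a clause in the previous configuration. The sets $\cl(\Neg(C))$ and $\Pos(C)$ have only grown. By Lemma~\ref{lem:support}, $C$ can therefore lose its support only if it had a full node, and the first such node $u$ lies in $B^+\setminus B$.

In that case Lemma~\ref{lem:lane}, applied to the old state, shows that $\Neg(C)$ meets all $q$ lanes of $u$. By (S2), it contains at least $q-1$ previously unpinned vertices of $R_u$. By \eqref{eq:hull}, each of them independently enters $\Pos(C)$ with probability at least $2^{-d}$. If any of them does, then $C$ is supported. So the probability that some clause loses its support is at most $s(1-2^{-d})^{q-1}<1$.

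Fix a choice of $\rho^+$ for which no clause loses its support, and apply Lemma~\ref{lem:compress} to the new configuration. This only removes black pebbles, and it restores the invariant.

No state supports the empty clause, so we must stop before the refutation ends. Hence $\Bl(G)\le(\ell+1)s+1$.
\end{proof}

\section{Conclusion and Open Problems}\label{sec:open}

The black-white pebbling price bounds the space of pebbling contradictions from below for every graph, both in resolution and in PCR. It determines the space up to a constant factor in functional calculus, whereas in resolution it can be too small by an almost quadratic factor.

Theorem~\ref{th:sep} leaves a gap of two logarithmic factors to the quadratic upper bound. Also, the graphs $H_p$ have size exponential in $p\log p$, as do the graphs of~\cite{KS91} from which they are built.

\begin{openproblem}
For bounded indegree, can $\Sp(\PF^2_G)$ be $\Omega(\BW(G)^2)$ with $\BW(G)$ unbounded? Can it be $\omega(\BW(G))$ for graphs of size polynomial in $\BW(G)$?
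\end{openproblem}

We do not know whether Theorem~\ref{th:sep} extends to PCR. A proof would have to distinguish PCR from functional calculus.

\begin{openproblem}
Is $\MSp(\PF^2_G)=O(\BW(G))$ for all DAGs of bounded indegree?
\end{openproblem}

Finally, the bounds of~\cite{BN11} for $k$-DNF resolution lose a $(k+1)$st root. Our matching argument does not appear to carry over to lines that are $k$-DNF formulas.

\begin{openproblem}
For fixed $k$ and $d>k$, does $k$-DNF resolution need formula space $\Omega(\BW(G))$ to refute $\PF^d_G$?
\end{openproblem}

\end{document}
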